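\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Eul}{\mathrm{Eul}}
\newcommand{\PP}{\mathbf P}
\newcommand{\Af}{\mathbf A}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\CC}{\mathbf C}
\newcommand{\OO}{\mathcal O}
\newcommand{\gc}{\mathfrak c}
\newcommand{\gm}{\mathfrak m}
\newcommand{\vp}{\varphi}

\title{Smoothing cycles of middle dimension on affine varieties\\
and counterexamples one dimension higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

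The first part of this paper deals with the smoothing of algebraic cycles
whose dimension is half that of the ambient variety. Let $X$ be a smooth
quasi-projective variety of dimension $n=c+d$ over a field of
characteristic $0$. A question going back to A.~Borel and A.~Haefliger [BH]
asks whether $\CH_d(X)$ is generated by classes of smooth closed
subvarieties. J.~Koll\'ar and C.~Voisin [KV] proved that it is when $2d<n$.
When $2d=n$, general position leaves finitely many double points, and
O.~Benoist [Be] showed that they cannot always be avoided. Write $\alpha(m)$
for the number of ones in the binary expansion of $m$. For every $d$ with
$\alpha(d+1)\geq3$, that is $d=6,10,12,13,14,\dots$, he constructed a
complex projective counterexample of dimension $2d$. We settle the case
$2d=n$ for affine varieties. Over $\CC$ the answer is then always positive,
and one subvariety is enough.

\begin{theorem}
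Let $X$ be a smooth connected affine variety of dimension $2d\geq2$ over a
field $k$ of characteristic $0$, and let $z\in\CH_d(X)$. Then $z$ is the
class of a smooth irreducible closed subvariety of $X$ in each of the
following cases:

(i) $k$ is algebraically closed;

(ii) $\alpha(d+1)\leq2$;

(iii) $z$ is divisible by $2^d$.
\end{theorem}

The proof rests on an algebraic form of the trick of H.~Whitney [W]: the
double points of an immersed subvariety can be removed as soon as their sum
vanishes in $\CH_0(X)$. Near a curve through the double points we describe
the subvariety by $d$ equations in a double cover of $X$, and we change
these equations so as to send the double points to infinity along the
curve. We then determine how the class of the double points can be changed
while $z$ stays fixed. We use the structure theorem for cycles of [KV] and
the theory of Euler class groups [BS], [DZ], [AF].

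Before [KV], H.~Hironaka [Hi] had treated the case $d\leq3$, $2d<n$, and
S.~Kleiman [Kl] had shown that $(c-1)!\,z$ is a combination of smooth
subvarieties when $2d\leq n+1$. In the middle dimension this gives an
integral statement only for $d\leq2$. Low-dimensional classes in algebraic
cobordism are studied by C.~Huang [Hu]. Counterexamples above the middle
dimension are given in [HRT], [BD] and [Be]. Our method needs $X$ to be
affine. It does not decide the projective case when $\alpha(d+1)\leq2$.

In the second part we show that Theorem 1 is sharp, by carrying Benoist's
obstruction over to affine varieties.

\begin{theorem}
Let $c$ be an integer with $\alpha(c+1)\geq3$.

(i) There is a smooth affine variety $X$ of dimension $2c$ over $\CC(t)$
such that $\CH^c(X)$ is not generated by classes of smooth closed
subvarieties.

(ii) For every $n\geq2c+1$ there is a smooth complex affine variety of
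dimension $n$ with the same property.
\end{theorem}

Thus the question of Borel and Haefliger has a positive answer for
$d$-cycles on all smooth affine $2d$-folds over all fields of
characteristic $0$ if and only if $\alpha(d+1)\leq2$.

\bigskip
\centerline{\bf SMOOTH SUBVARIETIES OF MIDDLE DIMENSION}
\bigskip

We follow [F] for intersection theory. In this part $X=\Spec A$ is smooth
and connected of dimension $n=2d$ over a field $k$ of characteristic $0$.
Replacing $k$ by its algebraic closure in $A$, we assume that $X$ is
geometrically connected. For $d=1$, Theorem 1 is Bertini's theorem, so we
take $d\geq2$. A general linear section of $X$ of codimension $d$ is smooth,
irreducible and of class $0$. It therefore does no harm if one of the
constructions below produces the empty subvariety.

\section{Removing double points}

\subsection{Nodal morphisms and their equations}

\begin{definition}
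Let $V$ be smooth of pure dimension $d$. A finite morphism $f:V\to X$ is
\emph{nodal} if it is unramified, its geometric fibres have at most two
points, and the complement of the diagonal in $V\times_XV$ is finite and
reduced. Its \emph{nodes} are the closed points of $X$ whose fibre has
length $2$.
\end{definition}

We write $\Sigma$ for the finite reduced scheme of nodes, $I_\Sigma$ for its
ideal, $Y$ for the reduced image of $f$ and $I$ for the ideal of $Y$. Away
from $\Sigma$ the morphism $f$ is a closed immersion, so $f_*[V]=[Y]$. At a
node the two geometric branches are transversal.

Let $x$ be a node and $\kappa$ its residue field. The algebra $\kappa'$ of
the fibre is \'etale of degree $2$ over $\kappa$. Fix $\tau_x\in\kappa'$
with $\kappa'=\kappa\oplus\kappa\tau_x$ and $\tau_x^2\in\kappa^\times$. The
node is \emph{split} if $\kappa'\simeq\kappa\times\kappa$. The conormal
space
$$N_x=\ker\bigl((\gm_x/\gm_x^2)\otimes_\kappa\kappa'\longrightarrow
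\Omega_V\otimes\kappa'\bigr)$$
is free of rank $d$ over $\kappa'$.

\begin{definition}
A basis $(u_1,\dots,u_d,v_1,\dots,v_d)$ of $\gm_x/\gm_x^2$ is
\emph{adapted} if the elements $u_i+\tau_xv_i$ form a basis of $N_x$.
\end{definition}

\begin{remark}
Every basis of $N_x$ comes from an adapted basis. Indeed, over
$\bar\kappa$ the two families $(u_i\pm\sqrt{\tau_x^2}\,v_i)_i$ are then
bases of the conormal spaces of the two branches, and these spaces are
complementary. If the node is split, these two bases can be chosen
independently over $\kappa$. In that case every nonzero element of
$\bigwedge^n\gm_x/\gm_x^2$ is the determinant of an adapted basis.
\end{remark}

\begin{proposition}
Let $f:V\to X$ be nodal. Suppose that $I_\Sigma$ is generated by the entries
of a row $\vp^0=(u^0,v^0)\in A^d\times A^d$ which gives an adapted basis at
every node. Then $[Y]$ is the class of a smooth irreducible closed
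subvariety of $X$.
\end{proposition}

\begin{proof}
We may assume that $V$ is not empty. We allow $\Sigma$ to be empty.

\smallskip\noindent
\textsc{The curve.} The row $\vp^0$ defines a morphism
$Y\setminus\Sigma\to\PP^{n-1}$, and $d<n-1$. Choose
$e=(e',e'')\in k^d\times k^d$ such that $[e]$ is not in its image and
$e',e''$ are linearly independent. Let $\ell_1,\dots,\ell_n$ be linear
coordinates on $k^n$ in which $e=(0,\dots,0,1)$. Put
$$\gc=\bigl(\ell_1(\vp^0),\dots,\ell_{n-1}(\vp^0)\bigr)\subset A$$
and let $C$ be the subscheme it defines. Then $C\cap Y=\Sigma$ as sets, and
$C$ is a smooth curve near $\Sigma$. Its structure elsewhere plays no role.

\smallskip\noindent
\textsc{The double cover.} Let $T$ be a finite set of closed points of $Y$
which contains $\Sigma$ and meets every irreducible component of $Y$. For
$x\in T\setminus\Sigma$ put $\tau_x=1$. Let $A_T$ be the semilocal ring of
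$X$ at $T$ and $\gm$ its radical. Put $R=\OO(V)$ and $R_T=R\otimes_AA_T$.
The map $R\to R_T$ is injective, by the choice of $T$.

Choose $\tau_1\in R$ lifting all the $\tau_x$. By Nakayama's lemma,
$R_T=A_T+A_T\tau_1$. Since $\tau_1^2$ is congruent to a unit of $A_T$ modulo
$\gm R_T$, we have $\tau_1^2=2b\tau_1+a_1$ with $b\in\gm$ and
$a_1\in A_T^\times$. Multiply $\tau_1-b$ by an element of $A$ which equals
$1$ on $T$ and clears denominators. We obtain $\tau\in R$ lifting the
$\tau_x$, and $a\in A$ with no zero on $T$, such that $\tau^2=a$ in $R$.

We are free to add to $a$ any element of $I$. By Bertini's theorem we may
thus assume that the divisor of $a$ on $X\setminus Y$ is smooth and not
empty. Put
$$B=A[t]/(t^2-a),\qquad \widetilde X=\Spec B.$$
Then $\widetilde X$ is geometrically irreducible, and it is smooth over a
neighbourhood of $C\cup T$. The homomorphism $B\to R$, $t\mapsto\tau$, is
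surjective over a neighbourhood of $C\cup T$. Let $J$ be its kernel.

\smallskip\noindent
\textsc{The equations.} Put $\psi^0=u^0+tv^0\in B^d$. We claim that its
entries lie in $J+\gc^2B$. It suffices to check this at the points
$y\in\widetilde X$ above $\Sigma$, since the ideal is trivial elsewhere. At
such a point $\widetilde X\to X$ is \'etale and $V$ is a smooth subvariety
of $\widetilde X$. As $\vp^0$ is adapted, the entries of $\psi^0$ lie in
$J_y+\gm_y^2$ and give a basis of the conormal space of $V$. On a suitable
tangent vector to $C$ the differential of $\psi^0$ takes the value
$e'+t(y)e''$, which is not zero. Hence $J_y+\gc B_y=\gm_y$, so that
$\gm_y^2\subset J_y+\gc^2B_y$. This proves the claim.

We get a row $\psi$ of $d$ elements of $J$ with
$\psi\equiv\psi^0\bmod\gc^2B$. It generates $J$ above $\Sigma$. It also does
so above $C\setminus\Sigma$, where its value is a nonzero multiple of
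$e'+te''$ and so does not vanish. Above $T\setminus\Sigma$ the ideal $\gc$
is trivial and $J$ is locally generated by $d$ elements. Adding elements of
$\gc^2J$ to the entries of $\psi$, we make it generate $J$ there as well.

Write $\psi=u+tv$ and $\vp=(u,v)\in A^n$. Since $\vp\equiv\vp^0\bmod\gc^2$,
the functions $\ell_1(\vp),\dots,\ell_{n-1}(\vp)$ lie in $\gc$ and generate
it near $C$. They have no common zero $x\in T\setminus\Sigma$. Indeed at
such a point $\vp(x)\neq0$, because the fibre of $V$ has length $1$, and
$u(x)+v(x)=0$; so $\vp(x)$ is not a multiple of $e$.

As $X$ is affine, we can now choose $h\in A$, equal to $1$ on $C\cup T$,
such that over $U=\{h\neq0\}$ the following hold:

(a) the preimage $\widetilde U\subset\widetilde X$ of $U$ is smooth;

(b) $f^{-1}(U)$ is the zero scheme of $u+tv$ in $\widetilde U$;

(c) the set of common zeros of $\ell_1(\vp),\dots,\ell_{n-1}(\vp)$ in $U$ is
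$C$.

For any row $(u',v')\in A^n$, the fibre of the scheme $\{u'+tv'=0\}$ over a
point $x\in X$ has length $2$ if $u'(x)=v'(x)=0$, and length at most $1$
otherwise. In particular the zeros of $\vp$ in $U$ are the nodes. Using this
and (b), choose $m$ such that
$$h^m(1-h)^m\in(\vp)A\qquad\text{and}\qquad h^mI\subset(\psi)B,$$
and put $N=2m+2$. The next lemma controls what a change of $\vp$ modulo
$h^N$ does along the boundary of $U$.

\begin{lemma}
Let $\vp'=(u',v')\in A[\sigma]^n$ be congruent to $\vp$ modulo $h^N$, and
let $\mathcal V\subset\widetilde U\times\Af^1$ be the zero scheme of
$\psi'=u'+tv'$. There is $\varepsilon\in A[\sigma]$, congruent to $1$ modulo
$h$, with the following property: for every $g\in I$ there is
$w\in A[\sigma]$ such that $\varepsilon g-h^2w$ vanishes on $\mathcal V$.
\end{lemma}

\begin{proof}
Write $h^m(1-h)^m=\sum b_j\vp_j$. Then $\sum b_j\vp'_j=h^m\varepsilon$ with
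$\varepsilon\equiv1\bmod h$. On $\mathcal V$ we have $tv'_i=-u'_i$ and
$tu'_i=-av'_i$. Hence $h^m\varepsilon t$ agrees on $\mathcal V$ with some
$\theta\in A[\sigma]$. Now write $h^mg=\sum\beta_i\psi_i$ with
$\beta_i\in B$. On $\mathcal V$ we get
$$h^mg=\sum\beta_i(\psi_i-\psi'_i)=h^N(w_0+w_1t),\qquad
w_0,w_1\in A[\sigma].$$
As $h$ is invertible on $\mathcal V$, it follows that
$\varepsilon g=h^2(h^m\varepsilon w_0+\theta w_1)$ there.
\end{proof}

\noindent
\textsc{The modification.} Put
$$\vp^1=(u^1,v^1)=\vp+h^N\bigl(1-\ell_n(\vp)\bigr)e.$$
This does not change the first $n-1$ coordinates $\ell_i(\vp)$, and
$\vp^1=e$ on $C$. By (c), the row $\vp^1$ has no zero in $U$.

We obtain transversality by an elementary transformation, as in the Bertini
theorem of R.~Swan [S]. Let $L\subset A$ be a finite-dimensional subspace
containing $1$ and generators of the algebra $A$. Let $M$ be the space of
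$d\times d$ matrices with entries in $L$. For $\Theta\in M$ put
$$\vp^2=(u^2,v^2)=(u^1+h^N\Theta v^1,\;v^1),$$
and let $V_\Theta\subset\widetilde U$ be the zero scheme of $u^2+tv^2$. The
row $\vp^2$ has no zero in $U$. So the finite morphism $V_\Theta\to U$ has
fibres of length at most $1$, and it is a closed immersion.

Let $\mathcal Z\subset\widetilde U\times M$ be the family of the $V_\Theta$.
It has no point where $v^1=0$, and it is an affine bundle of codimension $d$
over the open set $\{v^1\neq0\}$ of $\widetilde U$. By (a) and generic
smoothness, $V_\Theta$ is smooth of dimension $d$, or empty, for general
$\Theta$. Distinct geometric points of $V_\Theta$ have distinct images in
$U$, and $L$ separates these images. Hence the complement of the diagonal in
$\mathcal Z\times_M\mathcal Z$ is an affine bundle over an open subset of
$\widetilde U\times\widetilde U$, and is geometrically irreducible. Since
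$d>0$, the square of the generic fibre of $\mathcal Z\to M$ is therefore
irreducible or empty. So the general $V_\Theta$ is geometrically irreducible
or empty. Fix a general $\Theta$ and let $Y'$ be the closure in $X$ of the
image of $V_\Theta$.

\smallskip\noindent
\textsc{Conclusion.} Apply Lemma 1 to $\vp'=\vp+\sigma(\vp^2-\vp)$. It shows
that the closure in $X\times\Af^1$ of the image of $\mathcal V$ meets
$\{h=0\}$ inside $(Y\cap\{h=0\})\times\Af^1$.

Let $x$ be a closed point of $Y'$ with $h(x)=0$. Then
$x\in Y\setminus\Sigma$, so there are $g_1,\dots,g_d\in I$ with independent
differentials at $x$. The corresponding functions $\varepsilon g_i-h^2w_i$,
taken at $\sigma=1$, vanish on $Y'$ and have the same differentials at $x$.
Thus $Y'$, which is reduced of dimension $d$, lies near $x$ in a smooth
variety of dimension $d$. It is therefore smooth at $x$, and so it is smooth
everywhere.

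It remains to compare the classes. The fibres of $\mathcal V$ at $\sigma=0$
and $\sigma=1$ are smooth of codimension $d$, so $\mathcal V$ is smooth over
$\Af^1$ along them. Take the sum of the components of $\mathcal V$ which
meet one of these fibres, push it forward to $U\times\Af^1$, and let
$\mathcal Y$ be the closure of this cycle in $X\times\Af^1$. The fibres
$\mathcal Y_0$ and $\mathcal Y_1$ are rationally equivalent, and they agree
with $[Y]$ and $[Y']$ on $U$. They have no component in $\{h=0\}$, because
$Y\cap\{h=0\}$ has dimension less than $d$ by the choice of $T$. Hence
$[Y']=[Y]$ in $\CH_d(X)$.
\end{proof}

\subsection{The class of the double points}

We now replace the hypothesis of Proposition 1 by a condition in $\CH_0(X)$.
Let $\Eul(A)$ be the Euler class group of $A$. A finite reduced subscheme
$\Sigma\subset X$ together with a basis $\omega$ of $I_\Sigma/I_\Sigma^2$
has a class $(\Sigma,\omega)\in\Eul(A)$. This class depends on $\omega$ only
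through its determinant, and it is additive for disjoint unions. We need two
results.

\smallskip
(E1) [BS, Theorem 4.2] \emph{If $(\Sigma,\omega)=0$, then $\omega$ lifts to
a system of $n$ generators of $I_\Sigma$.}

(E2) [DZ, Theorem 3.8], [AF, Theorem 3 and Proposition 3.2.4] \emph{There
is an exact sequence
$$\mathrm{Um}_{n+1}(A)/\mathrm E_{n+1}(A)\longrightarrow\Eul(A)
\longrightarrow\CH_0(X)\longrightarrow0,$$
whose first term consists of the unimodular rows of length $n+1$ up to
elementary transformations. If $a_1,\dots,a_n$ define a finite reduced
scheme $\Sigma'$, the row $(a_1,\dots,a_{n+1})$ is sent to a class of the
form $(\Sigma',\omega')$.}

\begin{proposition}
Let $f:V\to X$ be nodal, with $[\Sigma]=0$ in $\CH_0(X)$. Then $f_*[V]$ is
the class of a smooth irreducible closed subvariety of $X$.
\end{proposition}

\begin{proof}
Choose $\omega$ adapted at every node. By (E2), the class $-(\Sigma,\omega)$
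is the image of a unimodular row $(u,v,\lambda)\in A^d\times A^d\times A$.
Since $n+1\geq\dim Y+2$, the elementary group of $A/I$ acts transitively on
unimodular rows of length $n+1$ (the stable range theorem, [Ba]). Elementary
matrices lift to $A$, so we may assume that $u_1=v_1=1$ on $Y$.

Replace $u$ by $u+\Theta\cdot(v,\lambda)$, where $\Theta$ is a general
$d\times(d+1)$ matrix with entries in the $k$-span of finitely many
generators of $I$. The new $u$ has no zero on $Y$ and none where
$(v,\lambda)=0$. At any other point, the vanishing of $u$ imposes $d$
independent affine conditions on $\Theta$. Hence $Y_1=\{u=0\}$ is smooth of
dimension $d$, or empty, and is disjoint from $Y$. In the same way, replace
$v$ by $v+\Theta'\cdot(u,\lambda)$. Then $Y_2=\{v=0\}$ has the same
properties, and $\Sigma'=Y_1\cap Y_2$ is finite and reduced.

The morphism $V\sqcup Y_1\sqcup Y_2\to X$ is nodal, with nodes
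$\Sigma\sqcup\Sigma'$. Its class is $f_*[V]$, since $Y_1$ and $Y_2$ are
complete intersections. All our transformations were elementary, so
$-(\Sigma,\omega)=(\Sigma',\omega')$ for some $\omega'$. The nodes in
$\Sigma'$ are split, so by Remark 1 we may take $\omega'$ adapted. By (E1),
the bases $\omega$ and $\omega'$ together lift to generators of the ideal of
$\Sigma\sqcup\Sigma'$. Proposition 1 applies.
\end{proof}

\section{Changing the class of the double points}

\subsection{Presentations of a cycle}

\begin{definition}
A \emph{presentation} $(Z,E)$ consists of a smooth variety $Z$, not
necessarily connected, a flat projective morphism $p:Z\to X$, and a vector
bundle $E$ on $Z$ which has rank $d+r$ on each component of relative
dimension $r$. It is \emph{positive} if the global sections of $E$ span
$H^0(\zeta,E)$ for every subscheme $\zeta$ of length at most $3$ of a
geometric fibre of $p$.
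\end{definition}

Let $X_0\subset X$ be a dense open set over which $p$ is smooth. Let $H$ be
the closure in $\Hilb^2(Z/X)$ of the part lying over $X_0$, and let
$\pi:H\to X$ be the projection. Let $E^{[2]}$ be the tautological bundle on
$H$, whose fibre at $\zeta$ is $H^0(\zeta,E)$. On each irreducible component
of $H$, its rank equals the dimension of the component. We put
$$z(Z,E)=p_*c_{\rm top}(E)\in\CH_d(X),\qquad
\delta(Z,E)=\pi_*\bigl(c_{\rm top}(E^{[2]})\cap[H]\bigr)\in\CH_0(X).$$
The dimension counts in the next lemma follow [KV, Proposition 2.1].

\begin{lemma}
If $(Z,E)$ is positive, there is a nodal morphism $f:V\to X$ with
$f_*[V]=z(Z,E)$ and $[\Sigma]=\delta(Z,E)$.
\end{lemma}

\begin{proof}
Take a general section in a finite-dimensional $k$-space which generates the
$A$-module $H^0(Z,E)$. Its zero scheme $V$ is smooth of dimension $d$ and
has class $c_{\rm top}(E)$. Below, $r,r',r''$ are the relative dimensions at
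the points considered.

By flatness, triples of distinct points in a fibre of $p$ depend on
$n+r+r'+r''$ parameters. Each imposes $3d+r+r'+r''$ conditions, so $V$
contains none. In particular $f=p|_V$ is finite. Pairs of distinct points in
a fibre over $X\setminus X_0$ depend on fewer than $n+r+r'$ parameters and
impose $n+r+r'$ conditions, so $V$ contains none of them either.

The locus where $dp$ has rank $n-j$ has an image of dimension at most $n-j$,
since the characteristic is $0$. So this locus has dimension at most
$n-j+r$. The tangent lines killed by $dp$ thus depend on at most $n+2r-1$
parameters. Each imposes $n+2r$ conditions, so $f$ is unramified.

The zeros of the induced section of $E^{[2]}$ are therefore pairs of
distinct points over $X_0$. There $H$ is smooth and our sections generate
$E^{[2]}$, so the zero scheme is finite and reduced. It maps isomorphically
onto $\Sigma$, and the complement of the diagonal in $V\times_XV$ is an
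\'etale double cover of it.
\end{proof}

We shall use the following theorem [KV, Theorem 1.6]: \emph{on a smooth
projective variety $\overline X$ in characteristic $0$, every cycle class is
a sum of push-forwards of products of divisors under flat morphisms
$Z\to\overline X$ with $Z$ smooth and projective.} The slicing argument of
A.~Kresch and A.~Vistoli [KrV] makes these morphisms finite.

\begin{lemma}
Let $1\leq j\leq n$ and $\xi\in\CH^j(X)$. There are a finite flat morphism
$p:Z\to X$ with $Z$ smooth, and a vector bundle $F$ of rank $j$ on $Z$, such
that $p_*c_j(F)=\xi$.
\end{lemma}

\begin{proof}
Extend $\xi$ to a smooth projective compactification $\overline X$. Write it
as a sum of terms $p_*(D_1\cdots D_{r+j})$, with $p:Z\to\overline X$ flat of
relative dimension $r$. If $r>0$, write $D_1$ as a difference of two
divisors, each a sum of $n+1$ very ample ones. In either linear system,
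containing a given component of a geometric fibre imposes at least $n+1$
conditions. So a general member is smooth and contains no such component. It
is then flat over $\overline X$ of relative dimension $r-1$. By induction we
reach $r=0$ in all terms. Absorb the signs in the divisors, take the
disjoint union, put $F=\bigoplus\OO(D_i)$ and restrict to $X$.
\end{proof}

\subsection{The classes obtained from presentations}

Let $\Gamma$ be the commutative group of units of $\CH^*(X)$ of the form
$1+z+\delta$, with $z\in\CH_d(X)$ and $\delta\in\CH_0(X)$. To a presentation
we attach
$$\gamma(Z,E)=1+z(Z,E)+\delta(Z,E)\in\Gamma.$$
This takes disjoint unions to products. Indeed, the additional part of $[H]$
for $Z\sqcup Z'$ is $[Z\times_XZ']$, because this fibre product is flat and
generically smooth over $X$. By the projection formula it contributes
$z(Z,E)\,z(Z',E')$ to $\delta$. The classes of positive presentations thus
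form a submonoid $\Gamma^+$ of $\Gamma$.

For a smooth projective variety $W$ we write $s(W)=\int_Wc(T_W)^{-1}$. If
$\dim W=d$ and $L$ is a line bundle on $W$ with first Chern class $\lambda$,
the Chern roots $g_1,g_2$ of $L^{[2]}$ satisfy
\begin{equation}
\int_{\Hilb^2W}(g_1^n+g_2^n)=-\frac12\int_W(1+\lambda)^n\,c(T_W)^{-1}.
\end{equation}
To see this, pull back to the blow-up of the diagonal of $W\times W$, which
is a double cover of $\Hilb^2W$. The roots become $\lambda_1$ and
$\lambda_2-D$, where $D$ is the exceptional divisor. We have
$\lambda_1^n=\lambda_2^n=0$, and $\sum_{i\geq1}(-D)^i$ pushes forward to
$-c(T_W)^{-1}$ on the diagonal [F, Corollary 4.2.2]. This gives (1). In
particular $s(W)$ is even.

\begin{proposition}
(i) For every $z\in\CH_d(X)$, the set $\Gamma^+$ contains an element
$1+z+\delta$.

(ii) $\Gamma^+$ is a subgroup of $\Gamma$, and it contains the class of
every presentation.

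(iii) $\Gamma^+$ contains $1+\frac{s(W)}2\,\eta$ for every $\eta\in\CH_0(X)$
and every smooth projective $k$-variety $W$ of dimension $d$.
\end{proposition}

\begin{proof}
(i) Apply Lemma 3 with $j=d$. The variety $Z$ is affine, so the presentation
is positive.

(ii) Let $\eta=\sum m_i[x_i]\in\CH_0(X)$. By Serre's splitting theorem [Ba],
the element $n[\OO_X]+\sum m_i[\OO_{x_i}]$ of $K_0(X)$ is the class of a
vector bundle $F$ of rank $n$. Its total Chern class is $1+\xi$, with
$\xi=-(n-1)!\,\eta$ [F, Example 15.3.1]. The presentation
$(X\times\PP^d,F\boxtimes\OO(2))$ is positive. The top Chern class of its
bundle is $\xi\times[\PP^d]$, so $z=0$. On $H=X\times\Hilb^2\PP^d$ the
tautological bundle is $F\boxtimes\OO(2)^{[2]}$, with top Chern class
$$(g_1^n+\xi)(g_2^n+\xi)=\xi\,(g_1^n+g_2^n).$$
The substitution $w=\lambda+\lambda^2$ gives
$$\operatorname{Res}_{\lambda=0}
\frac{(1+2\lambda)^{2d}\,d\lambda}{(\lambda+\lambda^2)^{d+1}}
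=\operatorname{Res}_{w=0}\frac{(1+4w)^{d-1/2}\,dw}{w^{d+1}}
=\binom{2d}d.$$
By (1) we get $\delta=\rho\,\eta$ with $\rho=\frac12\binom{2d}d(n-1)!$.
Hence $\Gamma^+$ contains $1+\rho\,\CH_0(X)$.

Let $\gamma\in\Gamma^+$. By (i) there is $\gamma'\in\Gamma^+$ such that
$\gamma\gamma'=1+\delta$ with $\delta\in\CH_0(X)$. Then
$$\gamma^{-1}=\gamma'\,(1+\delta)^{\rho-1}(1-\rho\delta)\in\Gamma^+,$$
so $\Gamma^+$ is a group.

Now let $(Z,E)$ be any presentation and let $L$ be very ample on $Z$. For
$m\geq0$ put
$$\gamma(m)=\gamma(Z,E\otimes L^m)=1+z(m)+\delta(m).$$
This lies in $\Gamma^+$ for large $m$. In $K_0(Z)$ the element $[L]-1$ is
nilpotent, and $[E\otimes L^m]=\sum\binom mi[E]([L]-1)^i$. The functor
$E\mapsto E^{[2]}$ is exact. So $z(m)$ and $\delta(m)$ are finite sums
$\sum\binom mi\xi_i$ with fixed classes $\xi_i$. The quotient
$$\frac{\gamma(m+1)}{\gamma(m)}=1+\Delta z(m)+
\bigl(\Delta\delta(m)-z(m)\,\Delta z(m)\bigr),$$
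where $\Delta$ is the difference operator, has the same form. Repeating this
operation, we first kill the term in $\CH_d(X)$ and then the term in
$\CH_0(X)$. Thus, for some $l$ and all $m$, the element $\gamma(m)$ lies in
the subgroup generated by $\gamma(m+1),\dots,\gamma(m+l)$. By descending
induction, $\gamma(0)\in\Gamma^+$.

(iii) By Lemma 3 with $j=n$, write $-\eta=p_*c_n(F)$ for a finite flat
morphism $p:X'\to X$. Consider the presentation $(X'\times W,\,
F\boxtimes\OO_W)$. It has $z=0$. Take $X_0$ such that $p$ is \'etale over
it. The scheme $H$ is the union of $H_1=X'\times\Hilb^2W$ and of the closure
$H_2$ of the set of pairs over $X_0$ with distinct images in $X'$. These two
parts are disjoint over $X_0$.

Since $X'$ is affine, a general section of $F$ has finitely many zeros, all
above $X_0$ and no two in the same geometric fibre. It induces a section of
the tautological bundle with no zero on $H_2$. So $H_2$ contributes nothing
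to $\delta$. On $H_1$ the bundle is $F\boxtimes\OO_W^{[2]}$. One Chern root
$g_1$ of $\OO_W^{[2]}$ is zero, so the top Chern class is $c_n(F)\,g_2^n$.
By (1) we get $\delta=\frac{s(W)}2\,\eta$, and we conclude by (ii).
\end{proof}

The varieties $W$ play the part of Whitney's immersed sphere with one double
point. The following lemma is a special case of the computations of E.~Rees
and E.~Thomas [RT]. We give explicit varieties, defined over $\mathbf Q$.

\begin{lemma}
Let $\mu$ be the greatest common divisor of the integers $s(W)/2$, for $W$
smooth projective of dimension $d$ over $k$. Then $\mu$ divides $2^{d-1}$,
and $\mu=1$ if $\alpha(d+1)\leq2$.
\end{lemma}

\begin{proof}
We have $s((\PP^1)^d)=(-2)^d$. Put $b_i=s(\PP^i)=(-1)^i\binom{2i}i$; its
$2$-adic valuation is $\alpha(i)$. If $\alpha(d+1)\leq2$, write $d+1=i+j$,
where $i\geq j$ are powers of $2$. If $j=1$, then $s(\PP^d)/2$ is odd. If
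$j\geq2$, let $W\subset\PP^i\times\PP^j$ be a smooth hypersurface of
bidegree $(1,1)$. Then $s(W)$ is the coefficient of $x^iy^j$ in
$$\bigl(x(1+x)+y(1+y)+2xy\bigr)(1+x)^{-i-1}(1+y)^{-j-1}.$$
So $s(W)=b_{i-1}b_j+b_ib_{j-1}+\frac12b_ib_j\equiv2\bmod4$.
\end{proof}

\noindent
\textbf{Application: proof of Theorem 1.} By Lemma 2 and Proposition 2, it
is enough to show that $1+z\in\Gamma^+$. By Proposition 3, the group
$\Gamma^+$ contains $1+\mu\,\CH_0(X)$ and an element $1+z+\delta$. So it is
enough to find such an element with $\delta$ divisible by $\mu$.

In case (i) the group $\CH_0(X)$ is divisible. Indeed every point lies on an
irreducible closed curve, whose normalization is affine and so has a
divisible Picard group. In case (ii) we have $\mu=1$. In case (iii) write
$z=2^dz'$ and choose $1+z'+\delta'\in\Gamma^+$. Then
$$(1+z'+\delta')^{2^d}=1+z+2^{d-1}\bigl(2\delta'+(2^d-1)z'^2\bigr),$$
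and $\mu$ divides $2^{d-1}$. \qed

\begin{remark}
Let $\overline X$ be a smooth complex projective variety of dimension $2d$,
and let $D$ be any effective ample divisor on it. By Theorem 1, the group
$\CH_d(\overline X)$ is generated by subvarieties whose singular points all
lie in $D$. By [Be], these singular points cannot always be removed.
\end{remark}

\bigskip
\centerline{\bf NON-SMOOTHABLE CYCLES ON AFFINE VARIETIES}
\bigskip
\setcounter{section}{0}

In this part $c$ is an integer with $\alpha(c+1)\geq3$. The obstruction we
use is that of O.~Benoist [Be]: the double point formula, read modulo $4$.
His real examples already give affine counterexamples over $\mathbf R$, once
a hypersurface without real points is removed. To reach complex affine
varieties we work over $\CC(t)$, and we remove a hypersurface all of whose
closed points have degree divisible by $4$.

\section{The double point number modulo 4}

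We need the following case of [RT, Theorem 3]: \emph{if $W$ is a closed
stably almost complex manifold of real dimension $2j>0$, then
$s(W)=\int_Wc(T_W)^{-1}$ is even, and it is divisible by $4$ if
$\alpha(j+1)\geq3$.}

Let $X$ be a smooth complex projective variety of dimension $2c$. For a map
$f:M\to X$ from a closed stably almost complex manifold, put
$$\nu(f)=\int_Mc(f^*T_X)\,c(T_M)^{-1}.$$
If $M$ has real dimension $2c$, put $D(f)=(f_*[M])^2-\nu(f)$. For a
holomorphic immersion with only transversal double points, $D(f)$ is twice
their number [F, \S9.3].

\begin{lemma}
Suppose that $H_*(X,\ZZ)$ has no torsion and that $c_i(X)$ is divisible by
$2$ for all $i>0$. Then there is a function $q:H_{2c}(X,\ZZ)\to\ZZ/4$ such
that $q(f_*[M])\equiv D(f)$ for all $f$ as above. It satisfies
$$q(y+y')=q(y)+q(y')+2\,y\cdot y'.$$
\end{lemma}

\begin{proof}
As there is no torsion, the map $MU_{2c}(X)\to H_{2c}(X,\ZZ)$ is onto. Its
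kernel is generated by the products of a manifold $W$ of real dimension
$2j>0$ with a map $g:M\to X$ [CS]. The additive function $\nu$ takes the
value $s(W)\nu(g)$ on such a product. If $j=c$, then $4$ divides $s(W)$. If
$j<c$, then $s(W)$ is even and $\nu(g)\equiv s(M)\equiv0\bmod2$. So $\nu$
induces a homomorphism $H_{2c}(X,\ZZ)\to\ZZ/4$, and we put
$q(y)=y^2-\nu(y)$.
\end{proof}

\section{The counterexamples}

Embed $\PP^c$ by $\OO(4)$ and project it from a general point of one secant
line. Quartics separate subschemes of length $4$, and also $1$-jets at two
points. So the image $Y$ has degree $4^c$, and its only singularity is one
transversal double point. We regard $Y$ as a subvariety of $\PP^N_\CC$,
where $N+1$ is a large power of $2$.

By [AK], if a smooth subvariety of $\PP^N$ of dimension greater than $2c$
contains $Y$, then its general section by a hypersurface of large degree
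containing $Y$ is smooth. So $Y$ lies in a smooth complete intersection $P$
of dimension $2c+1$, cut out by equations of even degrees. Let $F_0,F_1$ be
general forms of the same large even degree vanishing on $Y$. Put
$$X_t=P\cap\{F_0+tF_1=0\},\qquad B=P\cap\{F_0=F_1=0\},$$
and let $X_K$ be the generic member of this pencil, over $K=\CC(t)$. Let $h$
be the hyperplane class.

For general $t\in\CC$ the variety $X_t$ is a smooth complete intersection,
so its homology has no torsion. Moreover
$c(X_t)\equiv(1+h)^{N+1}\equiv1\bmod2$. Hence Lemma 5 applies to $X_t$, and
$q([Y])=2$. Let $\Lambda\subset H_{2c}(X_t,\ZZ)$ be the subgroup generated
by $[Y]$ and $h^c$. The numbers $h^{2c}$ and $h^c\cdot[Y]$ are even. So is
$[Y]^2$, which is congruent to $2+s(\PP^c)$ modulo $2$. Therefore $q$ is
additive on $\Lambda$.

\begin{lemma}
Let $Z\subset X_K$ be an integral subvariety of dimension $c$. For general
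$t\in\CC$, the class of its specialization $Z_t$ lies in $\Lambda$.
\end{lemma}

\begin{proof}
If $Z\subset B_K$, then $Z_t$ is supported on $B$. Otherwise $Z$ meets the
generic fibre of $P\setminus B\to\PP^1$. It then determines a subvariety
$\overline Z\subset P$ of dimension $c+1$ such that
$Z_t-\overline Z\cdot X_t$ is supported on $B$. The class of $\overline Z$
is an integral multiple of $h^c$, by the Lefschetz theorem. So it suffices
to show that $H_{2c}(B,\ZZ)$ maps into $\Lambda$.

The variety $B\setminus Y$ is a general linear section of codimension $2$ of
$P\setminus Y$, for a suitable projective embedding. It is smooth of
dimension $2c-1$. The Lefschetz theorem for quasi-projective varieties [GM,
II.1.2] gives
$$H^{2c-2}(B\setminus Y,\ZZ)=H^{2c-2}(P\setminus Y,\ZZ)=H^{2c-2}(P,\ZZ)
=\ZZ\,h^{c-1}.$$
By Poincar\'e duality on $B\setminus Y$, the localization sequence in
Borel--Moore homology reads
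$$H_{2c}(Y,\ZZ)\longrightarrow H_{2c}(B,\ZZ)\longrightarrow
H^{2c-2}(B\setminus Y,\ZZ).$$
So $H_{2c}(B,\ZZ)$ is generated by $[Y]$ and $h^{c-1}\cap[B]$. Both map into
$\Lambda$.
\end{proof}

\begin{lemma}
There is an effective ample divisor $Q\subset X_K$ all of whose closed
points have degree divisible by $4$ over $K$.
\end{lemma}

\begin{proof}
Let $e\geq8c$ be a power of $2$. Choose a finite morphism
$X_K\to\PP^{2c}_K$, and let $Q$ be the preimage of the hypersurface
$\sum_{i=0}^{2c}t^ix_i^e=0$. Let $K'$ be the residue field of a closed point
of $Q$, and consider a place of $K'$ above $t=0$, of ramification index $r$.
Two nonzero terms of the equation have the same valuation at this place. So
$e$ divides $r(i-j)$ for some $i,j$ with $0<i-j\leq2c$, and hence $4$
divides $r$. The degree $[K':K]$ is the sum of these indices $r$.
\end{proof}

\noindent
\textbf{Application: proof of Theorem 2.} (i) Take the smooth affine variety
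$X=X_K\setminus Q$. Suppose that $[Y_K\cap X]$ is a combination of classes
of smooth closed subvarieties. Then $[Y_K]=\sum m_i[Z_i]$ in $\CH_c(X_K)$,
where each $Z_i$ is integral and is smooth outside $Q$; some of them may lie
in $Q$. Let $f_i:V_i\to X_K$ be given by a resolution of $Z_i$ which is an
isomorphism outside $Q$. By the self-intersection formula, the zero-cycle
class
$$f_i^*f_{i*}[V_i]-c_c(f_i^*T_{X_K}-T_{V_i})$$
vanishes on $V_i\setminus f_i^{-1}(Q)$. It therefore comes from
$f_i^{-1}(Q)$, and its degree is divisible by $4$ by Lemma 7.

Specialize at a general $t\in\CC$. This degree is $D(f_{i,t})$, so
$q([Z_{i,t}])=0$. By Lemma 6 the classes $[Z_{i,t}]$ lie in $\Lambda$, where
$q$ is additive. We get $q([Y])=0$, a contradiction.

(ii) Extend $X$ to a smooth affine complex variety $\mathcal X$ of dimension
$2c+1$, over an open subset of $\Af^1$. The restriction
$\CH^c(\mathcal X)\to\CH^c(X)$ is onto, and it takes smooth subvarieties to
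smooth or empty ones. This settles the case $n=2c+1$. For larger $n$ take
$\mathcal X\times\Af^{n-2c-1}$. Restriction to a slice
$\mathcal X\times\{a\}$ is onto on $\CH^c$, and finitely many given smooth
subvarieties meet a general slice transversally. \qed

\medskip
Together with Theorem 1, and with [KV] applied to a compactification when
$n<2c$, this gives the exact range for these codimensions.

\begin{corollary}
Suppose that $\alpha(c+1)\geq3$. The group $\CH^c(X)$ is generated by
classes of smooth closed subvarieties for every smooth complex affine
variety $X$ of dimension $n$ if and only if $n\leq2c$.
\end{corollary}

\section*{References}
\begingroup
\parindent=0pt \parskip=3pt \small

[AF] Asok A., Fasel J.: Euler class groups and motivic stable cohomotopy,
with an appendix by M.K. Das, J. Eur. Math. Soc. 24 (2022);
arXiv:1601.05723.

[AK] Altman A.B., Kleiman S.L.: Bertini theorems for hypersurface sections
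containing a subscheme, Comm. Algebra 7 (1979).

[Ba] Bass H.: Algebraic $K$-theory, Benjamin, New York (1968).

[BD] Benoist O., Debarre O.: Smooth subvarieties of Jacobians, \'Epijournal
G\'eom. Alg\'ebrique (2023).

[Be] Benoist O.: On the subvarieties with nonsingular real loci of a real
algebraic variety, Geom. Topol. 28 (2024).

[BH] Borel A., Haefliger A.: La classe d'homologie fondamentale d'un espace
analytique, Bull. Soc. Math. France 89 (1961).

[BS] Bhatwadekar S.M., Sridharan R.: The Euler class group of a Noetherian
ring, Compositio Math. 122 (2000).

[CS] Conner P.E., Smith L.: On the complex bordism of finite complexes,
Publ. Math. IH\'ES 37 (1969).

[DZ] Das M.K., Zinna Md.A.: ``Strong'' Euler class of a stably free module
of odd rank, J. Algebra 432 (2015).

[F] Fulton W.: Intersection theory, second edition, Springer, Berlin (1998).

[GM] Goresky M., MacPherson R.: Stratified Morse theory, Springer, Berlin
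(1988).

[Hi] Hironaka H.: Smoothing of algebraic cycles of small dimensions, Amer.
J. Math. 90 (1968).

[HRT] Hartshorne R., Rees E., Thomas E.: Nonsmoothing of algebraic cycles on
Grassmann varieties, Bull. Amer. Math. Soc. 80 (1974).

[Hu] Huang C.: Smoothing low-dimensional cycles in algebraic cobordism,
arXiv:2605.04347.

[Kl] Kleiman S.L.: Geometry on Grassmannians and applications to splitting
bundles and smoothing cycles, Publ. Math. IH\'ES 36 (1969).

[KrV] Kresch A., Vistoli A.: On coverings of Deligne--Mumford stacks and
surjectivity of the Brauer map, Bull. London Math. Soc. 36 (2004).

[KV] Koll\'ar J., Voisin C.: Flat pushforwards of Chern classes and the
smoothability of cycles below the middle dimension, Ann. of Math. 200
(2024); arXiv:2311.04714.

[RT] Rees E., Thomas E.: On the divisibility of certain Chern numbers,
Quart. J. Math. Oxford 28 (1977).

[S] Swan R.G.: A cancellation theorem for projective modules in the
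metastable range, Invent. Math. 27 (1974).

[W] Whitney H.: The self-intersections of a smooth $n$-manifold in
$2n$-space, Ann. of Math. 45 (1944).

\endgroup
\end{document}
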